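\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{theorem-non}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

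\title{Universal Bounds on Structure Constants and Limits of Unitary Vertex Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the structure constants of a unitary vertex algebra of CFT type are bounded by a universal function of the conformal weights. It follows that every sequence of such algebras with bounded spectrum has a convergent subsequence. This proves the boundedness conjecture of Gem\"unden and Keller for all unitary vertex algebras. We then use the same estimate to show that every simple unitary vertex operator algebra is energy-bounded and strongly local, as conjectured by Carpi, Kawahigashi, Longo and Weiner.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the existence of limits of vertex algebras (VA) and vertex operator algebras (VOA). We show that a sequence of unitary VAs has a convergent subsequence as soon as the dimensions of its weight spaces stay bounded. The reason is an a priori bound on three point functions, which holds in all unitary VAs with the same constants.

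Physicists meet such sequences in the AdS/CFT correspondence, where one takes the large $N$ limit of a family of conformal field theories (CFT). Gem\"unden and Keller \cite{GK19,GK22} set up a framework for these limits; for limits of full CFTs see also \cite{RW04}. They identify the weight spaces of the members $V^N$ of the sequence through connecting maps, and study the \emph{structure constants} $C_{abc}$ defined in a homogeneous basis by
\[
Y(b,z)c=\sum_a z^{\wt a-\wt b-\wt c}\,C_{abc}\,a\ .
\]
Their main theorem \cite[Theorem 2.3]{GK22} says that the direct limit is a VA if the \emph{spectrum} $\dim V^N_{(n)}$ converges and, in addition, all structure constants converge. The second hypothesis is the hard one to check. It cannot simply be dropped, because a sequence may alternate between two VAs with the same spectrum. They conjecture that under mild assumptions the structure constants at least stay bounded, so that a limit exists along a subsequence. They prove this for nested oligomorphic permutation orbifolds of a fixed VA \cite[Theorem 4.6]{GK22}.

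We prove the conjecture assuming only unitarity. By a \emph{unitary VA} we always mean a unitary M\"obius VA of CFT type, for example a simple unitary VOA. Our first result, theorem~\ref{thm:bound}, needs no assumption on the spectrum:

\begin{theorem-non}
For every $d\geq1$ there is a constant $K_d$ such that in every unitary VA and every homogeneous orthonormal basis,
\[
|C_{abc}|\leq K_d\,(1+\wt a+\wt c)^{d-\frac12}\qquad\text{whenever }\wt b=d\ .
\]
The exponent $d-\frac12$ is optimal.
\end{theorem-non}

In physics language, a chiral CFT cannot be arbitrarily strongly coupled, whatever its central charge and however many fields it has. Our second result, theorem~\ref{thm:limit}, is the resulting limit theorem:

\begin{theorem-non}
Let $V^N$ be unitary VAs with $\sup_N\dim V^N_{(n)}<\infty$ for every $n$. Then a subsequence converges to a grading-restricted unitary VA.
\end{theorem-non}

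If the spectrum is unbounded, a limit still exists as an ultraproduct. Unitarity cannot be weakened to non-degeneracy of the two point function, as we show in section~\ref{ss:vir}. For permutation orbifolds, however, we can do without unitarity and also without the nesting conditions of \cite{GK22}; see section~\ref{ss:perm}.

Universal bounds on certain three point functions of light fields are known from the numerical bootstrap \cite{CR10}. For unitary VOAs, on the other hand, it was open whether the structure constants of even a single field in a single VOA grow polynomially in the other two weights. Such \emph{energy bounds} are part of the conjecture of Carpi, Kawahigashi, Longo and Weiner that every simple unitary VOA is strongly local, and hence defines a conformal net \cite[Conjecture 8.18]{CKLW18}. Carpi, Tanimoto and Weiner \cite{CTW22} showed that energy bounds of optimal order imply strong locality. Building on this and on \cite{CT23}, a recent preprint of OpenAI \cite{OAI26} proves the conjecture for strongly rational VOAs, with constants that depend on the VOA. Henriques and Tener showed that every conformal net comes from a strongly local VOA, and gave several equivalent forms of the conjecture \cite{HT25,HT26}. Our third result, theorem~\ref{thm:strong}, settles the general case:

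\begin{theorem-non}
Every simple unitary VOA is energy-bounded and strongly local.
\end{theorem-non}

Let us describe the idea behind the bound. If it failed, then after rescaling we would find a field $a$ whose two point function tends to zero while its higher correlation functions do not. Let $h_k$ be the lowest weight that survives in the operator product of $k$ copies of $a$, for $k=2,4,8,\ldots$. It is positive, since the vacuum has dropped out. By reflection positivity, the leading term cannot vanish when the $k$ fields sit at the corners of a regular polygon. The rotational symmetry of the polygon then forces $k$ to divide $h_k$. But the leading term must also have a singular operator product with itself, which gives $h_{2k}<2h_k$. The ratios $h_k/k$ would thus form a decreasing sequence of positive integers.

Several tools are borrowed. We use the chessboard estimate of statistical mechanics \cite{FILS78}, and our norms are a geometric version of non-commutative $L^p$ norms \cite{AM82}. The idea of bounding a field by its commutator with itself is found in \cite{Buc90} and \cite{CTW22}. The passage from global to local energy bounds in section~\ref{s:strong} follows the method of \cite{CTW22}.

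We obtain $K_d$ by contradiction, and do not determine its dependence on $d$. In particular we leave open whether $|C_{abc}|\leq K^{\wt a+\wt b+\wt c}$ holds with a single constant $K$.

\section{Unitary vertex algebras and reflection positivity}

\subsection{Unitary vertex algebras}

We write $Y(a,z)=\sum_j a_{(j)}z^{-j-1}$, and $a_n:=a_{(n+\wt a-1)}$ for the mode that lowers the weight by $n$. For background see \cite{Kac98,CKLW18,RTT22}.

\begin{defn}\label{def:unitary}
A \emph{unitary VA} is a vertex algebra $V=\bigoplus_{n\geq0}V_{(n)}$ with $V_{(0)}=\C\vac$, equipped with the following data.
\begin{enumerate}
\item An action of $sl_2(\C)$ by operators $L_{-1},L_0,L_1$ annihilating $\vac$. Here $L_{-1}$ is the translation operator, $L_0$ is the grading, and
$[L_m,Y(a,z)]=\sum_{j=0}^{m+1}\binom{m+1}{j}z^{m+1-j}Y(L_{j-1}a,z)$.
\item An inner product, antilinear in the first argument, for which $\vac$ is a unit vector and $L_m^*=L_{-m}$.
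\item An antiunitary involutive automorphism $\theta$ commuting with the $L_m$, such that
\[
(u,Y(a,z)v)=\big(Y(e^{\bar zL_1}(-\bar z^{-2})^{L_0}\theta a,\bar z^{-1})u,v\big)\ .
\]
\end{enumerate}
We call $V$ \emph{grading-restricted} if all $V_{(n)}$ are finite dimensional.
\end{defn}

We denote by $\cH$ the Hilbert space completion of $V$, and by $P_E$ the projection onto weights at most $E$. For homogeneous vectors we put $C_{abc}:=(a,Y(b,1)c)$. In an orthonormal basis these are the structure constants.

A homogeneous vector $a$ of positive weight is \emph{quasiprimary} if $L_1a=0$, and \emph{real} if $\theta a=a$. We recall two consequences of the representation theory of $sl_2$. First, $\|L_{\pm1}\psi\|\leq\|(1+L_0)\psi\|$. Second, every $b\in V_{(d)}$ with $d\geq1$ can be written as
\be\label{decomp}
b=\sum_{j=0}^{d-1}L_{-1}^j(u^j+iv^j)\ ,\qquad \|u^j\|,\|v^j\|\leq\|b\|\ ,
\ee
with $u^j,v^j$ real quasiprimaries of weight $d-j$.

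\subsection{Correlation functions}

For real quasiprimaries $a_j$, let $\langle a_1(z_1)\cdots a_k(z_k)\rangle$ be the rational function whose expansion for $|z_1|>\cdots>|z_k|$ is the vacuum expectation value of $Y(a_1,z_1)\cdots Y(a_k,z_k)$ \cite{FHL93}. It does not depend on the order of the insertions. Its only poles are at $z_i=z_j$, of order at most $\wt a_i+\wt a_j$.

It is convenient to attach an insertion $a(\xi)$ to a non-zero tangent vector $\xi$ of the Riemann sphere, with $a(\lambda\xi)=\lambda^{\wt a}a(\xi)$. Then $a(z)$ stands for the choice $\xi=\partial_z$. For an open set $\cO$, let $\cF(\cO)$ be the span of the formal commutative monomials in insertions at distinct points of $\cO$. We include the empty monomial $1$, and also integrals of monomials over compact contours. Elements supported in disjoint sets can be multiplied.

A conformal or anticonformal automorphism $g$ of the sphere acts by $a(\xi)\mapsto a(g_*\xi)$, extended linearly in the first case and antilinearly in the second. Invariance under $sl_2(\C)$ and under $\theta$ says that $\langle gX\rangle$ equals $\langle X\rangle$ in the first case and $\overline{\langle X\rangle}$ in the second.

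Let $X$ be supported in the unit disc. Applying its fields to the vacuum gives components $X_n\in V_{(n)}$, with $X_0=\langle X\rangle\vac$. For a monomial of total weight $\Delta$, $X_n$ is a rational function of the positions, homogeneous of degree $n-\Delta$. With $\sigma(z)=1/\bar z$ and $\delta_\lambda(z)=\lambda z$, definition~\ref{def:unitary} gives
\be\label{radial}
\langle\sigma X'\cdot\delta_\lambda X\rangle=\sum_{n\geq0}\lambda^n\,(X'_n,X_n)\ .
\ee
This holds first for small $\lambda$, and then for $0<|\lambda|\leq1$ because the left hand side is holomorphic near that set. Let us record what we need from (\ref{radial}).

\begin{enumerate}
\item[(a)] \emph{Reflection positivity.} Let $D$ be a round disc and $\sigma_D$ the reflection in its boundary. Then $(X',X)_D:=\langle\sigma_DX'\cdot X\rangle$ is positive semidefinite on $\cF(D)$. We denote the seminorm by $\|X\|_D$. For the unit disc the associated Hilbert space is $\cH$. Any $\psi\in V$ is represented by Cauchy integrals around $0$, and its norm in the disc $|z|<r$ is $\|r^{-L_0}\psi\|$.
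\item[(b)] \emph{Monotonicity.} If $\overline D\subset D'$, then $\|X\|_{D'}\leq\|X\|_D$. Indeed, we can make the two discs concentric.
\item[(c)] \emph{Clustering.} For $X,Z$ supported in $\C^\times$, we have $\langle Z\cdot\delta_\lambda X\rangle\to\langle Z\rangle\langle X\rangle$ as $\lambda\to0$ or $\lambda\to\infty$, locally uniformly in the positions.
\item[(d)] \emph{Operator product expansion.} Suppose the insertions of a monomial $X$ of total weight $\Delta$ approach a point outside the support of $Z$, with mutual distances of order $\epsilon$. Then $\langle ZX\rangle=\langle Z\rangle\langle X\rangle+O(\epsilon^{1-\Delta})$.
\end{enumerate}

We will iterate the Cauchy--Schwarz inequality in the following standard form \cite{FILS78}.

\begin{lem}[Chessboard estimate]\label{lem:chess}
Let $p\geq2$ be a power of $2$, and let $F\geq0$ be a function of words $x=(x_j)_{j\in\Z/p\Z}$. Given a cut of the cycle into two arcs of length $p/2$, let $x'$ and $x''$ be the mirror symmetric words that agree with $x$ on the first and on the second arc. If $F(x)^2\leq F(x')F(x'')$ for all words and all cuts, then
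$F(x)^p\leq\prod_jF(x_j,\ldots,x_j)$.
\end{lem}

\begin{proof}
Cutting at the end of a run of at most $p/2$ equal letters and reflecting doubles the run. Hence if $F(x)>0$, all $F(x_j,\ldots,x_j)$ are positive. On the finite set of words $y$ in the letters $x_j$, consider $F(y)/\prod_jF(y_j,\ldots,y_j)^{1/p}$. This function satisfies the same inequality as $F$, so if $y$ maximizes it, then so do $y'$ and $y''$. Doubling runs leads to a constant maximizer, so the maximum is $1$.
\end{proof}

\subsection{Norms on strips}\label{ss:strips}

Let $\ell$ be a power of $2$. We identify the cylinder $\C/i\ell\Z$ with $\C^\times$ through $z=e^{2\pi w/\ell}$, and write
\be
a[w]:=a(\partial_w)=(2\pi z/\ell)^{\wt a}\,a(z)\ .
\ee
Translations act by $a[w]\mapsto a[w+w_0]$. The horizontal lines at heights $y$ and $y+\ell/2$ together form a round circle, and the reflection in it acts by $a[w]\mapsto a[\bar w+2iy]$.

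By a \emph{strip} we mean an open horizontal strip $S$ whose width $k$ is a power of $2$ with $1\leq k\leq\ell/2$. Put $p=\ell/k$. The reflections in the two sides of $S$ generate a dihedral group $\{g_1=1,g_2,\ldots,g_p\}$. We number it so that the strips $g_jS$, which tile the cylinder, are in cyclic order.

\begin{defn}
For $X,X_1,\ldots,X_p\in\cF(S)$ let
\[
\Lambda_S(X_1,\ldots,X_p):=\langle g_1X_1\cdots g_pX_p\rangle\ ,\qquad
\|X\|_S:=\Lambda_S(X,\ldots,X)^{1/p}\ .
\]
\end{defn}

The number under the root is non-negative by (a). It is important that it is finite for trivial reasons, being a correlation function at separated points.

\begin{lem}\label{lem:strip}
\begin{enumerate}
\item We have $|\Lambda_S(X_1,\ldots,X_p)|\leq\prod_j\|X_j\|_S$. Moreover $\|\cdot\|_S$ is a seminorm, $\|1\|_S=1$ and $|\langle X\rangle|\leq\|X\|_S$.
\item If $g$ is a translation or the reflection in a horizontal line, then $\|gX\|_{gS}=\|X\|_S$.
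\item If $S$ is cut into strips $S^1,\ldots,S^m$ of equal width and $X_j\in\cF(S^j)$, then $\|X_1\cdots X_m\|_S\leq\prod_j\|X_j\|_{S^j}$.
\item If $S'$ is one half of $S$, $X\in\cF(S')$, and $\sigma$ is the reflection in the midline of $S$, then $\|X\cdot\sigma X\|_S=\|X\|_{S'}^2$.
\end{enumerate}
\end{lem}

\begin{proof}
By (a) and Cauchy--Schwarz, $F=|\Lambda_S|$ satisfies the hypothesis of lemma~\ref{lem:chess}. This gives the first inequality. The triangle inequality follows by expanding $\Lambda_S(X+X',\ldots,X+X')$, and $\langle X\rangle=\Lambda_S(X,1,\ldots,1)$. Part (2) follows from covariance. For (3), write $\|X_1\cdots X_m\|_S^p$ as a correlation function and apply (1) and (2) to the finer tiling. For (4), note that the group of $S'$ consists of the $g_j$ and the $g_j\sigma$.
\end{proof}

Let $\cB(S)$ be the Banach space obtained from $\cF(S)$ and this seminorm. Lemma~\ref{lem:strip} extends to these spaces by continuity. The functionals $\Lambda_S(\,\cdot\,,X_2,\ldots,X_p)$ with $X_j\in\cF(S)$ and $\|X_j\|_S\leq1$ determine the norm. Identities in $\cB(S)$ can therefore be checked inside correlation functions. For the same reason, a locally bounded $\cB(S)$-valued function is holomorphic if its correlation functions are. In particular, monomials are holomorphic functions of their distinct positions.

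\section{Bounds on structure constants}\label{s:bounds}

\subsection{The setup}

Let $a$ be a real quasiprimary of weight $d$ in a unitary VA, and let $\ell\geq2^{d+1}$. Write $S_k:=\{|\im w|<k/2\}$ and
\be
M:=\sup_{|\im w|\leq1/4}\|a[w]\|_{S_1}\ .
\ee
This is finite by invariance under real translations. Our goal is to bound $M$ by a multiple of $\|a\|$. Throughout this section, constants $C$ never depend on $V$, $a$ or $\ell$.

For $k=1,2,4,\ldots,2^d$ define
\be
H_k(w_1,\ldots,w_k):=\prod_{i<j}(w_i-w_j)^{2d}\;a[w_1]\cdots a[w_k]\ .
\ee
The prefactor cancels the poles of all correlation functions between these insertions. Hence, for any strip $S$, $H_k$ is locally bounded and extends to a symmetric holomorphic function $S^{\times k}\to\cB(S)$.

\begin{lem}\label{lem:H}
Let $k\in\{2,4,\ldots,2^d\}$. On the polydisc $|w_j|\leq1/4$ we have
\[
\|H_k(w)\|_{S_k}\leq CM^k\ ,\qquad |\langle H_k(w)\rangle|\leq C\|a\|M^{k-1}\ ,
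\]
with $C$ depending only on $d$. Moreover $H_k-\langle H_k\rangle1$ vanishes at $w=0$ to order greater than $dk(k-2)$.
\end{lem}

\begin{proof}
Put $\rho_j=j-\frac{k+1}2$, and consider $\lambda\mapsto H_k(w+\lambda\rho)\in\cB(S_k)$ for $|\im\lambda|\leq1$. It is holomorphic. Since correlation functions are rational in the $z_j$, it grows at most exponentially in $|\re\lambda|$.

Cut $S_k$ into $k$ strips of width $1$. For $\im\lambda=\pm1$, each of them contains one of the $k$ insertions, at distance at most $1/4$ from its midline. By lemma~\ref{lem:strip}(3), the product of the insertions has norm at most $M^k$.

To bound its expectation value, apply Cauchy--Schwarz for the side of the top strip that separates the top insertion from the others. The others, together with their mirror images, contribute at most $M^{2k-2}$ by lemma~\ref{lem:strip}(1). The top insertion is at a distance $y\in[1/4,3/4]$ from that line, and contributes the two point function
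\[
\|a\|^2\left(\frac{\pi/\ell}{\sin(2\pi y/\ell)}\right)^{2d}\leq\pi^{2d}\|a\|^2\ .
\]
So the expectation value is at most $\pi^d\|a\|M^{k-1}$ in modulus.

The prefactor of $H_k$ grows polynomially in $\lambda$. Both estimates now follow from the three lines theorem, applied after multiplication by $e^{-\lambda^2}$. The last claim follows from (d), because the prefactor has degree $dk(k-1)$ and the total weight is $dk$.
\end{proof}

\subsection{A commutator estimate}

Next we show that a field is controlled by the singular part of its operator product with itself. Let $k\in\{1,2,\ldots,2^{d-1}\}$ be a power of $2$, let $\alpha$ be a multi-index, and put
\be
\phi[w]:=\frac1{\alpha!}(\partial^\alpha H_k)(w,\ldots,w)\ .
\ee
This is a Cauchy integral of monomials supported arbitrarily close to $w$. It transforms under translations and horizontal reflections in the same way as $a[w]$. In particular $\langle\phi\rangle:=\langle\phi[w]\rangle$ does not depend on $w$.

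The product $\phi[s/2]\phi[-s/2]\in\cB(S_{2k})$ is holomorphic for $s\neq0$, $|\im s|<2k$. It is the coefficient of $u^\alpha v^\alpha$ in the Taylor expansion of
\be\label{phiphi}
H_{2k}\left(\tfrac s2+u_1,\ldots,\tfrac s2+u_k,-\tfrac s2+v_1,\ldots,-\tfrac s2+v_k\right)\prod_{i,j=1}^k(s+u_i-v_j)^{-2d}\ .
\ee
It is even in $s$, so its principal part at $s=0$ has the form
\be\label{poles}
\sum_{r=1}^{dk^2+|\alpha|}e_r\,s^{-2r}\ ,\qquad e_r\in\cB(S_{2k})\ .
\ee

\begin{lem}\label{lem:comm}
Let $S^+=\{0<\im w<k\}$ be the upper half of $S_{2k}$. For $k/4\leq\im w\leq3k/4$ we have
\[
\big\|\phi[w]-\langle\phi\rangle1\big\|_{S^+}^2\leq C\sum_r\|e_r\|_{S_{2k}}\ ,
\]
with $C$ depending only on $d$, $k$ and $\alpha$.
\end{lem}

\begin{proof}
Write $\Gamma=\sum_r\|e_r\|_{S_{2k}}$. By translation invariance, $\phi$ is bounded in $\cB(S^+)$ on each closed substrip. Define
\[
G_\pm(y):=\int_{\im w=\eta}\frac{\phi[w]\,dw}{(w-iy)^2}\in\cB(S^+)\ ,
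\]
where $0<\eta<k$, with $\eta<y$ for $G_+$ and $\eta>y$ for $G_-$. By Cauchy's theorem the choice of $\eta$ does not matter. For $y>0$ put $\nu(y)=\|G_+(y)\|_{S^+}$. Then $\nu(y)\to0$ as $y\to\infty$. The reflection in the midline of $S^+$ shows that
\be\label{Gminus}
\|G_-(y)\|_{S^+}=\nu(k-y)\qquad(y<k)\ .
\ee

Now let $y\geq k/4$ and $\eta=k/8$, and consider the two elements of $\cB(S_{2k})$
\[
I_\pm:=\int_{\im w=\pm\eta}\int_{\im w'=\mp\eta}\frac{\phi[w]\,\phi[w']}{(w-iy)^2(w'+iy)^2}\,dw'\,dw\ .
\]
If $\sigma$ is the reflection in the real axis, then $I_+=G_+(y)\cdot\sigma G_+(y)$ and $I_-=G_-(-y)\cdot\sigma G_-(-y)$. By lemma~\ref{lem:strip}(4) and (\ref{Gminus}),
\[
\|I_+\|=\nu(y)^2\ ,\qquad\|I_-\|=\nu(y+k)^2\ .
\]
Substitute $w=t+s/2$ and $w'=t-s/2$, so that $t\in\R$ and $\im s=\pm2\eta$. The scalar kernel becomes $(t^2+(y+is/2)^2)^{-2}$, which is holomorphic for $|\im s|\leq2\eta$. In this region $\phi[s/2]\phi[-s/2]$ is bounded as $|\re s|\to\infty$, by clustering applied to the correlation function that defines its norm. For fixed $t$ we may therefore move the $s$-contour from one line to the other, picking up the residue at $s=0$. Real translations are isometric, so (\ref{poles}) gives
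\[
\|I_+-I_-\|\leq C\sum_r\|e_r\|\int_\R\left|\partial_y^{2r-1}(t^2+y^2)^{-2}\right|dt\leq C\,\Gamma\,y^{-4}\ .
\]
The last step uses that the $r$-th integral is a constant times $y^{-2-2r}$. Hence $\nu(y)^2\leq\nu(y+k)^2+C\Gamma y^{-4}$. Summing over $y,y+k,y+2k,\ldots$ yields
\be\label{nudecay}
\nu(y)\leq C\,\Gamma^{1/2}y^{-3/2}\qquad(y\geq k/4)\ .
\ee

To finish, we may assume $w=iy_0$ with $k/4\leq y_0\leq3k/4$. The Poisson integral
\[
B(y):=\frac1\pi\int_\R\frac{y}{t^2+y^2}\,\phi[t+iy_0]\,dt
\]
tends to $\phi[iy_0]$ in $\cB(S^+)$ as $y\to0$. By clustering, it tends to $\langle\phi\rangle1$ inside correlation functions as $y\to\infty$. Its derivative is $B'(y)=\frac1{2\pi}\left(G_+(y_0+y)+G_-(y_0-y)\right)$. Since correlation functions determine the norm,
\[
\big\|\phi[iy_0]-\langle\phi\rangle1\big\|_{S^+}\leq\frac1{2\pi}\int_0^\infty\big(\nu(y_0+y)+\nu(k-y_0+y)\big)\,dy\ .
\]
By (\ref{nudecay}) this is at most $C\Gamma^{1/2}$.
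\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop:main}
There is a constant $A_d$, depending only on $d$, such that $M\leq A_d\|a\|$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of triples $(V,a,\ell)$ with $M=1$ and $\|a\|\to0$. Fix a free ultrafilter on $\N$; all limits along the sequence are taken with respect to it.

For $k=2,4,\ldots,2^d$, form the ultraproduct of the Banach spaces $\cB(S_k)$. This is the space of bounded sequences modulo those whose norm tends to zero. By lemma~\ref{lem:H} and Cauchy's estimates, the $H_k$ define a symmetric holomorphic function $\hat H_k$ on the polydisc $|w_j|<1/4$ with values in this space. Its Taylor coefficients are the sequences of Taylor coefficients of the $H_k$. Define $h_k\in\Z\cup\{\infty\}$ by
\[
\text{order of vanishing of $\hat H_k$ at $0$}=h_k+dk(k-2)\ .
\]
Lemma~\ref{lem:H} shows that $\langle H_k\rangle\to0$ uniformly on the polydisc, and hence that
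\be\label{hpos}
h_k\geq1\ .
\ee

\emph{Step 1: If $h_k<\infty$, then $k$ divides $h_k$.}
Let $\Phi(w)$ be the lowest homogeneous term of $\hat H_k(w)$, divided by $\prod_{i<j}(w_i-w_j)^{2d}$. This is a non-zero symmetric rational function, homogeneous of degree $h_k-dk$.

Suppose $w$ consists of $k/2$ distinct points above the real axis and $k/2$ distinct points below. Let $w'$ consist of the upper points and their mirror images, and $w''$ of the lower points and their mirror images. Write $X(w)=a[w_1]\cdots a[w_k]$. For small $\epsilon>0$, parts (3) and (4) of lemma~\ref{lem:strip} give
\[
\|X(\epsilon w)\|_{S_k}^2\leq\|X(\epsilon w')\|_{S_k}\,\|X(\epsilon w'')\|_{S_k}\ .
\]
Passing to the ultraproduct and then letting $\epsilon\to0$, we obtain
\be\label{PhiCS}
\|\Phi(w)\|^2\leq\|\Phi(w')\|\,\|\Phi(w'')\|\ .
\ee
By homogeneity, $\|\Phi\|$ is invariant under rotations about the origin. So (\ref{PhiCS}) holds equally for the reflection in any line through the origin. It follows that
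\[
F(r_1,\ldots,r_k):=\big\|\Phi\big(r_1e^{\pi i/k},r_2e^{3\pi i/k},\ldots,r_ke^{(2k-1)\pi i/k}\big)\big\|\ ,\qquad r_j>0\ ,
\]
satisfies the hypothesis of lemma~\ref{lem:chess}. A non-zero polynomial cannot vanish on a product of rays, so $F$ is not identically zero. Hence $F(r,\ldots,r)>0$ for some $r$. In other words, $\Phi(w)\neq0$ when $w$ is a certain regular $k$-gon centered at $0$. Multiplication by $\zeta=e^{2\pi i/k}$ permutes its corners, so that
\[
\Phi(w)=\Phi(\zeta w)=\zeta^{h_k-dk}\,\Phi(w)\ .
\]
Thus $\zeta^{h_k}=1$.

\emph{Step 2: If $h_k<\infty$ and $k<2^d$, then $h_{2k}<2h_k$.}
Choose $\alpha$ with $|\alpha|=h_k+dk(k-2)$ such that the corresponding Taylor coefficient of $\hat H_k$ is non-zero, and form $\phi$. Then $\|\phi[ik/2]\|_{S^+}=\|\phi[0]\|_{S_k}$ does not tend to zero, whereas $\langle\phi\rangle$ does. By lemma~\ref{lem:comm}, one of the $e_r$ does not tend to zero.

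By (\ref{phiphi}), the homogeneous term of $H_{2k}$ of degree $h+2dk(2k-2)$ contributes to $\phi[s/2]\phi[-s/2]$ only the power of $s$ with exponent
\[
h+2dk(2k-2)-2dk^2-2|\alpha|=h-2h_k\ .
\]
So $e_r$ is a fixed linear combination of the Taylor coefficients of $H_{2k}$ with $h=2h_k-2r$. This proves $h_{2k}<2h_k$.

\emph{Step 3: $h_2<2d$.}
Apply lemma~\ref{lem:comm} with $k=1$ and $\alpha=0$, so that $\phi=a$ and $\langle\phi\rangle=0$. It gives $1=M^2\leq C\sum_r\|e_r\|$. Here $e_r$ is a fixed linear combination of Taylor coefficients of $H_2$ of degree $2d-2r$, and the claim follows.

The three steps show that the numbers $h_{2^j}/2^j$ for $j=1,\ldots,d$ are integers, that they are strictly decreasing, and that the first is at most $d-1$. The last one is then at most $0$, contradicting (\ref{hpos}).
\end{proof}

\subsection{Structure constants}

We can now prove our first main result.

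\begin{thm}\label{thm:bound}
For every $d\geq1$ there is a constant $K_d$ such that the following holds in every unitary VA $V$, for every $b\in V_{(d)}$.
\begin{enumerate}
\item $\|P_EY(b,1)P_E\|\leq K_d(1+E)^d\|b\|$ for all $E\geq0$.
\item $|C_{abc}|\leq K_d(1+\wt a+\wt c)^{d-\frac12}\|a\|\|b\|\|c\|$ for all homogeneous $a,c\in V$.
\end{enumerate}
For no non-zero quasiprimary $b$ can either exponent be lowered.
\end{thm}

\begin{proof}
We have $Y(L_{-1}v,1)=[L_0,Y(v,1)]-(\wt v)Y(v,1)$. So each $L_{-1}$ in (\ref{decomp}) costs one power of the energy, and we may assume that $b$ is a real quasiprimary with $\|b\|=1$.

(1) As $\ell\to\infty$, the correlation functions on the cylinder converge to those on the plane. Proposition~\ref{prop:main} and lemma~\ref{lem:strip}(1) therefore give
\be\label{plane}
|\langle v_1(z_1)\cdots v_m(z_m)\rangle|\leq\prod_jA_{\wt v_j}\|v_j\|
\ee
for real quasiprimaries $v_j$, provided the $\im z_j$ lie in distinct intervals $[n+\frac14,n+\frac34]$, $n\in\Z$.

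Let $\mathbb H$ be the upper half plane and $\tau(z)=z+i$. Define the operator $\cT X:=b(i/2)\cdot\tau X$ on $\cF(\mathbb H)$. By translation invariance it is symmetric for $(\,,)_{\mathbb H}$. Let $\cF_0$ be the span of $1$ and the single insertions $v(z)$ with $\frac14\leq\im z\leq\frac34$. By analyticity in $z$ and (\ref{decomp}), $\cF_0$ is dense. For $X\in\cF_0$, (\ref{plane}) gives $\|\cT^mX\|\leq C_XA_d^m$ for all $m$, with $C_X$ depending on $X$. On the other hand, symmetry and Cauchy--Schwarz give
\[
\|\cT X\|\leq\|X\|^{1-2^{-j}}\,\|\cT^{2^j}X\|^{2^{-j}}\ .
\]
Letting $j\to\infty$ shows $\|\cT X\|\leq A_d\|X\|$ on $\cF_0$. By symmetry and density, the same holds on all of $\cF(\mathbb H)$. After a translation and a dilation, this says that
\be\label{halfplanes}
|\langle X'\,b(0)\,X\rangle|\leq A_d\,\delta^{-d}\,\|X'\|_{D_-}\|X\|_{D_+}\ ,\qquad D_\pm=\{\pm\im w>\delta/2\}\ ,
\ee
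for $X\in\cF(D_+)$ and $X'\in\cF(D_-)$.

The map $z=(1+iw)/(1-iw)$ sends $0$ to $1$ with derivative $2i$, and $\im w=(1-|z|^2)/|1+z|^2$. For $0<r<1$ and $\delta=1-r$, the image of $D_+$ therefore contains the closed disc $|z|\leq r$. The image of $D_-$ contains the mirror image of that disc. By (a), (b) and (\ref{halfplanes}),
\[
|(\psi',Y(b,1)\psi)|\leq A_d\,(1-r)^{-d}\,\|r^{-L_0}\psi'\|\,\|r^{-L_0}\psi\|\qquad(\psi,\psi'\in V)\ .
\]
Taking $r=(E+1)/(E+2)$ proves (1).

(2) We need to bound the individual modes $b_n$, which satisfy $b_n^*=(-1)^db_{-n}$. For $n\neq0$ we use a commutator argument as in \cite{CTW22}. Subtracting from the commutator formula its value at $n=0$ gives
\[
[b_n,b_{-n}]=\sum_{j=1}^{2d-1}\left(\binom{n+d-1}{j}-\binom{d-1}{j}\right)(b_{(j)}b)_0\ .
\]
The vector $b_{(j)}b$ has weight $2d-1-j$, and its norm is at most $C$ by (1). Applying (1) to this vector, we find for $1\leq n\leq m$ that
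\[
\|[b_n,b_{-n}]P_m\|\leq C\sum_{j=1}^{2d-1}n^jm^{2d-1-j}\leq C\,n\,m^{2d-2}\ .
\]
Let $\mu(m)$ be the norm of $b_n$ on $V_{(m)}$, which is also the norm of $b_{-n}$ on $V_{(m-n)}$. Then $\mu(m)^2\leq\mu(m-n)^2+Cnm^{2d-2}$, and $\mu(m)=0$ for $m<n$. At most $m/n$ iterations give $\mu(m)^2\leq Cm^{2d-1}$. This proves (2) when $\wt a\neq\wt c$.

For the zero mode we use covariance, in the manner of \cite[Proposition 3.1]{CTW22}. Let $U$ be the unitary on $\cH$ given by the disc automorphism $z\mapsto(z+\epsilon)/(1+\epsilon z)$. On smooth vectors for $L_0$,
\[
Ub_1U^*=\sum_n\beta_nb_n\ ,\qquad\text{where}\qquad\sum_n\beta_nz^{n+d-1}=\frac{(z-\epsilon)^d(1-\epsilon z)^{d-2}}{(1-\epsilon^2)^{d-1}}\ .
\]
The $\beta_n$ decay exponentially, and $\beta_0=-d\epsilon+O(\epsilon^3)$. Fix a small $\epsilon=\epsilon(d)$ with $\beta_0\neq0$. The operator $UL_0U^*$ is a fixed linear combination of $L_0$ and $L_{\pm1}$. Hence $\|(1+L_0)^sU^*\psi\|\leq C\|(1+L_0)^s\psi\|$ for every integer $s\geq0$, and by interpolation for $s=d-\frac12$. Solving for $b_0$ and using the bounds on the other modes gives $\|b_0\psi\|\leq C\|(1+L_0)^{d-1/2}\psi\|$.

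Finally, for a quasiprimary $b$ we have $\|b_{-n}\vac\|^2=\binom{n+d-1}{2d-1}\|b\|^2$ for $n\geq d$. This grows like $n^{2d-1}$, and its sum over $n\leq E$ grows like $E^{2d}$. So both exponents are optimal.
\end{proof}

\section{The large \texorpdfstring{$N$}{N} limit}

\subsection{The VA-limit}

Let us first fix what we mean by a limit.

\begin{defn}\label{def:conv}
A sequence $V^N$ of unitary VAs \emph{converges} to a grading-restricted unitary VA $V^\infty$ if the following holds. For each $n$ and all large $N$ there are unitary identifications $V^N_{(n)}\to V^\infty_{(n)}$, preserving the vacuum, under which all structure constants and all matrix elements of $L_{\pm1}$ and $\theta$ converge to those of $V^\infty$.
\end{defn}

In \cite{GK22} the identifications come from a \emph{grading-restricted direct system}. In our situation this is a directed system of injective linear maps $f_{MN}:V^M\to V^N$, preserving the grading and the vacuum, such that $\dim V^N_{(n)}$ is eventually constant for each $n$.

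\begin{thm}\label{thm:limit}
Let $(V^N)_{N\in\N}$ be a sequence of unitary VAs with $\sup_N\dim V^N_{(n)}<\infty$ for every $n$.
\begin{enumerate}
\item A subsequence converges to a grading-restricted unitary VA.
\item If the $V^N$ form a grading-restricted direct system with isometric connecting maps, then all its structure constants are bounded, and its VA-limit in the sense of \cite{GK22} exists along a subsequence.
\item If the $V^N$ are unitary VOAs with bounded central charges, then a subsequence converges to a unitary VOA.
\end{enumerate}
\end{thm}

\begin{proof}
By a diagonal argument we may assume that each $\dim V^N_{(n)}$ is eventually constant. Choose homogeneous orthonormal bases containing the vacuum, and use them to identify the weight spaces. In case (2), take instead the representatives of an orthonormal basis of the direct limit.

Every structure constant is bounded in $N$ by theorem~\ref{thm:bound}. So is every matrix element of $L_{\pm1}$ and of $\theta$. There are countably many of these numbers, so they all converge along a further subsequence.

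It remains to check the axioms, which we do as in \cite{GK22}. Evaluate the vacuum axioms, Borcherds' identity and the identities of definition~\ref{def:unitary} on basis vectors, with fixed mode numbers. Since there are no negative weights, only finitely many weight spaces contribute. Each axiom thus becomes a polynomial equation in finitely many of the numbers above and their conjugates, and it passes to the limit. This proves (1) and (2).

In case (3) the conformal vectors are bounded, as $\|\omega^N\|^2=c_N/2$. We may therefore assume that they and the $c_N$ converge. The Virasoro relations and the identities $\omega_{(m+1)}=L_m$ for $m=-1,0,1$ and $\theta\omega=\omega$ then pass to the limit as well.
\end{proof}

Because theorem~\ref{thm:bound} does not involve dimensions, there is also a version with no hypothesis at all.

\begin{prop}
Let $V^N$ be any sequence of unitary VAs and $\cU$ a free ultrafilter on $\N$. Let $V^\cU_{(n)}$ be the space of bounded sequences $v^N\in V^N_{(n)}$, modulo those with $\lim_\cU\|v^N\|=0$. Then $\bigoplus_nV^\cU_{(n)}$, with the termwise operations, is a unitary VA.
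\end{prop}

\begin{proof}
By theorem~\ref{thm:bound}, the bilinear maps $(b,c)\mapsto b_{(j)}c$ on fixed weight spaces are bounded uniformly in $N$. They therefore descend to the quotient, as do $L_{\pm1}$, $\theta$ and the inner product. For fixed weights and mode numbers, each axiom is a finite identity that holds termwise.
\end{proof}

\subsection{A non-example: small central charge}\label{ss:vir}

Let $V^N$ be the Virasoro VOA of central charge $c_N=\pi/N$. These VOAs all have the same spectrum. Their invariant bilinear forms are non-degenerate, since $c_N$ is irrational. A basis of $V^N_{(2)}$ consists of one vector $e=\lambda\omega$, and in any basis containing $e$ and the vacuum,
\be
C_{eee}=2\lambda\ ,\qquad C_{\vac ee}=\frac{\lambda^2c_N}2\ ,\qquad\frac{C_{eee}^2}{C_{\vac ee}}=\frac8{c_N}\to\infty\ .
\ee
So if the two point function is normalized, the three point function diverges. No subsequence has a limit with non-degenerate two point function, whatever the connecting maps. Positivity is therefore essential in theorem~\ref{thm:limit}.

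The same computation shows that theorem~\ref{thm:bound} contains a positive lower bound on the central charge of a non-trivial unitary VOA. This is a qualitative form of the bound $c\geq\frac12$ of \cite{FQS84}.

\subsection{An example: permutation orbifolds}\label{ss:perm}

Theorem~\ref{thm:limit} applies to orbifolds, cosets and extensions alike, provided they are unitary and have bounded spectrum. The result of \cite{GK22} on permutation orbifolds also allows a non-unitary seed VA. Let us show that in that case too, only the spectrum matters.

\begin{prop}
Let $V$ be a grading-restricted VA of CFT type, not necessarily unitary. Let $G_N$ be arbitrary permutation groups of finite sets $I_N$, and suppose that the weight spaces of $V^N=(V^{\otimes I_N})^{G_N}$ have dimensions bounded in $N$. Choose an inner product on $V$ for which the weight spaces are orthogonal and $\vac$ is a unit vector. Then in homogeneous orthonormal bases the structure constants of $V^N$ are bounded, and along a subsequence they converge to those of a grading-restricted VA.
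\end{prop}

\begin{proof}
By the proof of theorem~\ref{thm:limit}, it suffices to bound $C_{abc}$ for unit vectors $a,b,c\in V^{\otimes I}$ of weight at most $n$, uniformly in $I$. Decompose $a=\sum_Aa_A$ orthogonally, where $A\subset I$ is the set of tensor factors not in the vacuum. Then $|A|\leq n$. Do the same for $b$ and $c$.

A term $(a_A,Y(b_B,1)c_D)$ involves at most $3n$ factors. It is therefore at most $\kappa\|a_A\|\|b_B\|\|c_D\|$ in modulus, with $\kappa$ depending only on $V$ and $n$. As observed in \cite{GK22}, it vanishes if some point lies in exactly one of $A,B,D$. Otherwise the three sets are recovered from $P=A\cap B$, $Q=B\cap D$ and $R=D\cap A$. Hence
\[
|C_{abc}|\leq\kappa\sum_{P,Q,R}\|a_{R\cup P}\|\,\|b_{P\cup Q}\|\,\|c_{Q\cup R}\|\ .
\]
The sum is the trace of a product of three matrices, so it is at most the product of their Hilbert--Schmidt norms. A set of size at most $n$ is a union of two subsets in at most $3^n$ ways. Each of the three norms is thus at most $3^{n/2}$.
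\end{proof}

\section{Strong locality}\label{s:strong}

\subsection{Smeared fields}

Now let $V$ be a simple unitary VOA. It is of CFT type \cite[Proposition 5.3]{CKLW18}, so theorem~\ref{thm:bound} applies. In particular $\|a_n\psi\|\leq C(1+|n|)^d\|(1+L_0)^d\psi\|$ for $a\in V_{(d)}$, which means that $V$ is \emph{energy-bounded}. From here on, constants may depend on $V$ and $a$.

For a smooth function $f$ on the circle $\R/2\pi\Z$, the smeared field $a(f)=\sum_n\hat f_na_n$ is then a closable operator. It preserves the space $\cH^\infty$ of smooth vectors for $L_0$. Smeared fields with disjoint supports commute on $\cH^\infty$. One calls $V$ \emph{strongly local} if the von Neumann algebras generated by the closures of the fields in disjoint open intervals also commute.

We write $T(g)=\omega(g)$, and call a quasiprimary $a$ Hermitian if $a_n^*=a_{-n}$. We use the following known facts; see \cite[Sections 3 and 6]{CKLW18} and \cite[Section 2]{CTW22}.
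\begin{enumerate}
\item[(i)] For real $g$, $T(g)$ is essentially self-adjoint on $\cH^\infty$. There is a projective unitary representation $U$ of $\mathrm{Diff}_+(S^1)$, preserving $\cH^\infty$, in which $e^{itT(g)}$ implements the flow of $g$.
\item[(ii)] If $a$ is primary of weight $d$, then $U(\gamma)a(f)U(\gamma)^*=a\big(((\gamma')^{d-1}f)\circ\gamma^{-1}\big)$ \cite[Proposition 6.4]{CKLW18}. For $a=\omega$ the same holds up to a scalar, proportional to the integral of $f$ against the Schwarzian derivative of $\gamma$.
\item[(iii)] If $g\geq0$, then $T(g)$ is bounded from below \cite[Theorem 4.1]{FH05}.
\item[(iv)] An energy-bounded simple unitary VOA is strongly local if it is generated by a set of quasiprimaries whose von Neumann algebras in disjoint intervals commute \cite[Theorem 8.1]{CKLW18}.
\end{enumerate}

The method of \cite{CTW22} starts from a bound of order $d-1$ on a fixed mode. We use instead the pointwise bound of order $d$ in theorem~\ref{thm:bound}(1), which has the same behavior under scaling.

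\begin{lem}\label{lem:local}
Let $a$ be $\omega$ or a primary vector, of weight $d$. Let $g$ be smooth with $0\leq g\leq1$ and $g=1$ near $\supp f$. Choose $q$ such that $A:=T(g)+q\geq1$. Then there is a constant $C_f$ such that
\[
\|a(f)\psi\|\leq C_f\|A^{2d+2}\psi\|\qquad(\psi\in\cH^\infty)\ .
\]
\end{lem}

\begin{proof}
Put $s=d+1$. As a form, $a(f)=\frac1{2\pi}\int f(x)\,e^{ixL_0}Y(a,1)e^{-ixL_0}dx$. Let $0<\beta\leq2$, and let $Q_j$ be the spectral projection of $\beta L_0+1$ for $[2^j,2^{j+1})$. Theorem~\ref{thm:bound}(1) gives $\|Q_ja(f)Q_l\|\leq C\beta^{-d}2^{(j+l)d}\|f\|_1$. Summing over $j,l\geq0$, we obtain for every smooth $f$
\be\label{formbound}
|(\psi',a(f)\psi)|\leq C\beta^{-d}\|f\|_1\,\|(\beta L_0+1)^s\psi'\|\,\|(\beta L_0+1)^s\psi\|\ .
\ee

For $0<\epsilon\leq1$ let $A_\epsilon=A+\epsilon L_0=T(g+\epsilon)+q$. Choose a diffeomorphism $\gamma$ with $\gamma'=\beta/(g+\epsilon)$. This fixes $\beta$, and $0<\beta\leq1+\epsilon$. By (ii), $U(\gamma)A_\epsilon U(\gamma)^*=\beta L_0+\kappa$ for a scalar $\kappa$, and $\kappa\geq1$ because $A_\epsilon\geq1$. In particular $A_\epsilon$ is a bijection of $\cH^\infty$.

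Near $\supp f$, the derivative $\gamma'$ equals the constant $\beta/(1+\epsilon)\leq1$. The transformed test function in (ii) thus has $L^1$ norm at most $\beta^d\|f\|_1$. For $a=\omega$, the additional scalar is at most $C\|f\|_1$ in modulus. The powers of $\beta$ in (\ref{formbound}) now cancel, and we get
\be\label{localform}
|(\psi',a(f)\psi)|\leq C\|f\|_1\,\|A_\epsilon^s\psi'\|\,\|A_\epsilon^s\psi\|\ ,
\ee
with $C$ independent of $\epsilon$. The same holds for all derivatives of $f$.

By locality, $T(g-1)$ commutes with $a(f)$, so $[A_\epsilon,a(f)]=i(1+\epsilon)a(f')$. Writing $\psi'=A_\epsilon^s\psi''$, we have
\[
(\psi',a(f)\psi)=\sum_{j=0}^s\binom sj\,i^j(1+\epsilon)^j\,\big(\psi'',a(f^{(j)})A_\epsilon^{s-j}\psi\big)\ .
\]
By (\ref{localform}) this is at most $C_f\|\psi'\|\|A_\epsilon^{2s}\psi\|$ in modulus. Now let $\epsilon\to0$.
\end{proof}

\subsection{Strong locality of unitary VOAs}

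\begin{thm}\label{thm:strong}
Every simple unitary VOA is energy-bounded and strongly local.
\end{thm}

\begin{proof}
By unitarity, $V$ is a direct sum of highest weight Virasoro modules. It is therefore generated by $\omega$ and its Hermitian primary vectors. Let $F$ and $G$ be smeared fields of two such generators, supported in disjoint open intervals $I$ and $J$. By (iv), it suffices to show that their closures are affiliated with commuting von Neumann algebras. Their formal adjoints $F^\dagger$ and $G^\dagger$ are smeared fields with the same supports.

Lemma~\ref{lem:local} provides an integer $m$ and self-adjoint operators $A,B\geq1$, built from test functions supported in $I$ and $J$ respectively, such that
\[
\|F\psi\|\leq C\|A^m\psi\|\ ,\qquad\|G\psi\|\leq C\|B^m\psi\|\qquad(\psi\in\cH^\infty)\ .
\]
By (i) and (ii), $e^{itA}$ commutes with $G$ and $B$, and $e^{itB}$ commutes with $F$ and $A$.

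The dense subspace $\cH^\infty$ is invariant under $A$, $B$ and their unitary groups. A dense invariant subspace of smooth vectors of a Lie group representation is dense in the space of all smooth vectors \cite[Theorem 1.3]{Pou72}. So $\cH^\infty$ is a core for $A^m$, $B^m$ and $A^mB^m$, and each of these operators maps it onto a dense subspace. It follows that
\[
x:=\overline F A^{-m}\ ,\qquad y:=\overline G B^{-m}
\]
are bounded operators. Here $x$ commutes with $e^{itB}$, and $y$ commutes with $e^{itA}$.

For $\psi\in\cH^\infty$ we have
\[
xyA^mB^m\psi=FG\psi=GF\psi=yxA^mB^m\psi\ ,
\]
so $x$ commutes with $y$. On $\cH^\infty$ we have $x^*=A^{-m}F^\dagger$ and $y^*=B^{-m}G^\dagger$. For $\psi,\psi'\in\cH^\infty$ this gives
\begin{align*}
(B^m\psi',xy^*A^m\psi)&=(A^{-m}B^mF^\dagger\psi',B^{-m}A^mG^\dagger\psi)=(F^\dagger\psi',G^\dagger\psi)\\
&=(G\psi',F\psi)=(B^m\psi',y^*xA^m\psi)\ ,
\end{align*}
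so $x$ also commutes with $y^*$. Hence the von Neumann algebra generated by $x$ and the $e^{itA}$ commutes with the one generated by $y$ and the $e^{itB}$. Since $\overline F$ is the closure of $xA^m$, it is affiliated with the first algebra. In the same way $\overline G$ is affiliated with the second.
\end{proof}

Together with the results of Henriques and Tener \cite{HT25,HT26}, this shows that the construction of \cite{CKLW18} is a bijection between simple unitary VOAs and conformal nets, up to isomorphism.

\end{document}
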